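\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\tw}{^{(2)}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\Cech}{\check C}
\newcommand{\Tate}{\widehat H}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cone}{Cone}
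\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\im}{im}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{con}[thm]{Conjecture}

\begin{document}

\title{Real Lagrangians and the Frobenius morphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the mod $2$ cohomology of the real locus of a patchworked Calabi-Yau complete intersection, in every dimension and every degree, in terms of its Batyrev-Borisov mirror. It is isomorphic to the self-extensions of the Frobenius direct image of a line bundle on the mirror in characteristic two. Duality acts on these extensions as the identity. We take this as evidence that the fixed locus of an anti-symplectic involution is mirror to a Frobenius direct image. As an application, we express Betti numbers of real Calabi-Yau manifolds through Steenrod squares.
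\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of result}
Let $X$ be a projective Calabi-Yau manifold of dimension $n$ defined over $\R$. For a suitable K\"ahler form, complex conjugation is an anti-symplectic involution, and its fixed locus $\Sigma=X(\R)$ is Lagrangian. Casta\~no-Bernard, Matessi and Solomon built anti-symplectic involutions from Lagrangian torus fibrations and conjectured that they are mirror to the duality functor. They also pointed out that the mod $2$ cohomology of the fixed locus appears to be related to Hodge numbers \cite[Conjecture 1.3 and Section 5.4]{CMS}. Here we determine the mod $2$ cohomology of $\Sigma$ from the mirror, in all dimensions. The answer requires the mirror to be taken in characteristic two.

Let $Y$ be a smooth variety of dimension $n$ over a field $K$ of characteristic $2$, and let $F:Y\to Y\tw$ be the relative Frobenius morphism. For a line bundle $L$ on $Y$, the direct image $F_*L$ is a vector bundle of rank $2^n$.

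In Section~\ref{sec:pairs} we define a class $\cM$ of triples $(X,Y,L)$. Roughly, $X$ and $Y$ are Batyrev-Borisov mirror complete intersections in smooth toric varieties, each near a large complex structure limit. The variety $X$ is real and is obtained by Viro's patchworking with arbitrary signs. The variety $Y$ is defined over $K=k((t))$ with $k$ of characteristic $2$, and $L$ records the signs. The class contains the quintic threefold, its mirror, and their analogues in each dimension. We write $b_q(\Sigma)=\dim H^q(\Sigma;\F_2)$.

\begin{thm}\label{tm:main}
Let $(X,Y,L)$ be of class $\cM$. For every $q$,
\[
H^q(\Sigma;\F_2)\otimes K\;\simeq\;\Ext^q_{Y\tw}(F_*L,F_*L).
\]
The equality of dimensions also holds for a general member of the family of complete intersections containing $Y$, over any algebraically closed field of characteristic $2$.
\end{thm}

\begin{thm}\label{tm:dual}
Let $(X,Y,L)$ be of class $\cM$. The bundle $F_*L$ carries a non-degenerate symmetric form with values in $L\tw$. Taking adjoints with respect to this form is the identity on $\Ext^*(F_*L,F_*L)$. In particular, this algebra is commutative.
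\end{thm}

The relation with Hodge numbers follows from Theorem~\ref{tm:main}.

\begin{thm}\label{tm:ss}
Let $(X,Y,L)$ be of class $\cM$. There is a spectral sequence with
\[
E_1^{p,q}=H^q(Y,\Omega^p_Y),\qquad d_j:E_j^{p,q}\to E_j^{p+j,q+1},
\]
such that $b_q(\Sigma)=\sum_p\dim E_\infty^{p,q}$. On the subring generated by Chern classes of line bundles, $d_1=\Sq^2+c_1(L)$. Here $\Sq^2$ is a derivation that squares each such Chern class.
\end{thm}

When $Y$ is an ample hypersurface we obtain a closed formula. Let $P$ be the toric variety containing $Y$. The bundle $L$ is defined on $P$. Put $\Ch^q=H^{2q}(P(\C);\F_2)$ and $\delta=\Sq^2+c_1(L):\Ch^q\to\Ch^{q+1}$.

\begin{cor}\label{cor:fano}
Let $(X,Y,L)$ be of class $\cM$, with $Y$ a hypersurface and $P$ Fano. For $2q<n$, let $Z^q\subset\Ch^q$ be the kernel of $\delta$ if $2q<n-1$, and the kernel of $c_1(P)\,\delta$ if $2q=n-1$. Then
\[
b_q(\Sigma)=h^{n-q,q}(Y)+\dim\bigl(Z^q/\delta\Ch^{q-1}\bigr).
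\]
The remaining Betti numbers are determined by Poincar\'e duality and by $\chi(\Sigma)=\sum_p\chi(Y,\Omega_Y^p)$.
\end{cor}

\subsection{Mirror symmetry of fixed loci}

\subsubsection{Hodge numbers}
In dimension three, Casta\~no-Bernard and Matessi \cite{CM} found a long exact sequence that compares the mod $2$ cohomology of the fixed locus with that of $X$. Arg\"uz and Prince \cite{AP1,AP2} identified its connecting map with the squaring of divisors on the mirror. Matessi \cite{Ma} showed that for an involution twisted by a Lagrangian section the map becomes $D\mapsto D^2+DL$.

In higher dimensions the available model for these involutions is patchworking. Renaudineau and Shaw \cite{RS} constructed a spectral sequence from tropical homology to the homology of a patchworked hypersurface. Matessi and Renaudineau \cite{MR} proved mirror symmetry for the tropical homology of Calabi-Yau hypersurfaces. They deduced that $\Sigma$ is connected exactly when a divisor class on the mirror is non-zero mod $2$. This is the closest earlier work, and our class $\cM$ extends their setting to complete intersections. To our knowledge, no mirror description of all the Betti numbers was known in dimension $n\geq4$. Theorem~\ref{tm:main} gives one, and it attributes the squaring maps in dimension three to a single vector bundle.

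\subsubsection{Frobenius conjecture}
The following reasoning is motivation only. On a smooth torus fiber, the involution of \cite{CMS} is inversion. So the fixed locus meets the fiber in $2^n$ points, and it is the preimage of a section under fiberwise doubling. In a toric chart of the mirror, doubling corresponds to $y\mapsto y^2$, and the preimage of a section corresponds to the direct image of a line bundle. For toric varieties this correspondence is familiar; see \cite{HHL}, and see \cite{EL} for real toric Lagrangians in characteristic two. The charts of a Calabi-Yau mirror, however, are glued by maps like $y_1\mapsto y_1(1+y_2)$. These are compatible with squaring only if $(1+y_2)^2=1+y_2^2$. So the characteristic must be two, and then squaring is the Frobenius morphism.

\begin{con}\label{con:frob}
Over a Novikov field of characteristic $2$, homological mirror symmetry between $X$ and $Y\tw$ carries $\Sigma$ to $F_*L$.
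\end{con}

Holomorphic disks with boundary on $\Sigma$ are paired by the involution, so the mod $2$ Floer cohomology of $\Sigma$ is expected to equal its ordinary cohomology; compare \cite{FOOO}. Theorem~\ref{tm:main} is thus the prediction of Conjecture~\ref{con:frob} for morphism spaces. Theorem~\ref{tm:dual} is what the duality conjecture of \cite{CMS} predicts for a Lagrangian that is fixed pointwise. We prove these predictions without Floer theory. We do not prove either conjecture, and we do not compare the products on the two sides of Theorem~\ref{tm:main}.

\subsection{Idea of proof}
We write down a complex $\cK$ of free modules over $R=k[[t]]$. Over $K$ it computes $\Ext^*(F_*L,F_*L)$. Modulo $t$ it computes the homology of $\Sigma$. This gives an inequality between the two sides of Theorem~\ref{tm:main}. Equality amounts to showing that the cohomology of $\cK$ has no torsion.

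For this we use duality. On a torus with character lattice $N$, the ring $\O\otimes_{\O\tw}\O$ has a basis
\[
y^w[\xi]=y^{w-\xi}\otimes y^\xi,\qquad w\in N,\ \xi\in N/2N.
\]
The exchange of factors is $\iota(y^w[\xi])=y^w[\xi+w]$, and it fixes a basis element exactly when $w$ is even. Hence $\ker(1+\iota)/\im(1+\iota)$ is the Frobenius twist of the ring we started from. We prove that the same holds for a degeneration of hypersurfaces, and that there the sheaf $\im(1+\iota)$ has no cohomology. It follows that $H^*(\cK)$ is isomorphic to its own Frobenius twist. Twisting doubles the length of torsion, so the torsion is zero.

Several ingredients have antecedents. The complex $\cK$ is modeled on the double Koszul complex of Borisov and Mavlyutov \cite{BM}, with a group ring replacing the exterior algebra. Its reduction mod $t$ is related to the combinatorics of \cite{RS,MR}. The involution $\iota$ and the Frobenius map to its Tate cohomology occur for fields in \cite{DMP}, in connection with Witt groups. Our vanishing statement is an analogue of ordinarity in the sense of \cite{BK}.

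\section{Mirror pairs}\label{sec:pairs}

\subsection{The class $\cM$}
Fix $n,r\geq1$ and dual lattices $M_0,N_0$ of rank $n+r$. Let $\Delta_1,\dots,\Delta_r\subset M_0\otimes\R$ and $\nabla_1,\dots,\nabla_r\subset N_0\otimes\R$ be dual nef-partitions \cite{BB}. If $r=1$, this means a reflexive polytope and its polar. Let $M=M_0\oplus\Z^r$ and $N=N_0\oplus\Z^r$, paired using the dot product on $\Z^r$. Let $u_i$ be the standard basis of $\Z^r$, and put
\[
\cA_i=(\Delta_i\cap M_0)\times\{u_i\},\qquad \cB_i=(\nabla_i\cap N_0)\times\{u_i\}.
\]
These sets contain $\alpha_i=(0,u_i)\in M$ and $\beta_i=(0,u_i)\in N$ respectively. The cones spanned by $\cA=\bigcup\cA_i$ and by $\cB=\bigcup\cB_i$ are dual to each other \cite{BB}.

We assume given triangulations $\cT$ and $\cU$ of the convex hulls of $\cA$ and $\cB$ with the following properties.
\begin{itemize}
\item[(i)] The vertices of each maximal simplex form a basis of the lattice.
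\item[(ii)] The maximal simplices are the domains of linearity of convex functions, with values $\mu:\cA\to\Z$ and $\nu:\cB\to\Z$.
\item[(iii)] Each maximal simplex of $\cT$ contains all the $\alpha_i$, and each maximal simplex of $\cU$ contains all the $\beta_i$.
\end{itemize}
We identify a simplex with its set of vertices, and we allow the empty simplex. We write $\sigma\perp\tau$ if $\pair ab=0$ for all $a\in\sigma$ and $b\in\tau$.

The cones over $\cT$ define a toric variety $\widehat P$. By (iii), it is the total space of $H_1^{-1}\oplus\dots\oplus H_r^{-1}$ over a smooth projective toric variety $P$ of dimension $n+r$. The toric divisors $D_a$ of $P$ are indexed by the points $a\in\cA$ other than the $\alpha_i$, and $H_i$ is the sum of those with $a\in\cA_i$. So $H_1\otimes\dots\otimes H_r$ is anticanonical. The characters $y^b$ with $b\in\cB_i$ are sections of $H_i$. In a maximal simplex, the facet opposite $\alpha_i$ lies on the boundary, by (iii). Therefore
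\begin{equation}\label{eq:dualbasis}
\text{the vector dual to $\alpha_i$ in the dual basis belongs to $\cB_i$.}
\end{equation}
In particular, these sections generate $H_i$. In the same way, $\cU$ defines a vector bundle $\widehat P^\vee\to P^\vee$.

\begin{defi}
Choose $\eps:\cA\to\{0,1\}$ with $\eps(\alpha_i)=0$ for all $i$. For small $s>0$, let
\[
G_i=\sum_{a\in\cA_i}(-1)^{\eps(a)}s^{\mu(a)}x^a,\qquad X=\{G_1=\dots=G_r=0\}\subset P^\vee_\R.
\]
Let $k$ be a field of characteristic $2$, and put $R=k[[t]]$ and $K=k((t))$. For units $c_b\in R^\times$, let
\[
f_i=\sum_{b\in\cB_i}c_b\,t^{\nu(b)}y^b,\qquad Y=\{f_1=\dots=f_r=0\}\subset P_K.
\]
Let $L$ be the line bundle of the divisor $\sum(1-\eps(a))D_a$, on $P$ or on $Y$. We say that $(X,Y,L)$ is of \emph{class $\cM$}.
\end{defi}

The condition $\eps(\alpha_i)=0$ only fixes the overall sign of each equation. We regard $G=\sum G_i$ and $f=\sum f_i$ as fiberwise linear functions on $\widehat P^\vee$ and $\widehat P$.

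\subsection{The complex $\cK$}\label{ssec:K}
Let $C$ be the set of lattice points in the cone spanned by $\cB$. Put $\alpha=\sum\alpha_i$ and $\deg w=\pair\alpha w$. Each $w\in C$ is a positive integer combination of the vertices of a unique simplex of $\cU$, called its \emph{support}. Extend $\nu$ linearly over the cone on each simplex, and put $e_w=t^{\nu(w)}y^w$. By convexity, the $e_w$ with $w\in C$ are a basis of a graded $R$-algebra $S$. It is generated by the $e_b$ with $b\in\cB$, and $S/tS$ is the Stanley-Reisner ring $k[\cU]$. We have $f=\sum c_be_b\in S_1$. For $\lambda\in M$, put
\[
h_\lambda=\sum_{b\in\cB}\pair\lambda b\,c_be_b.
\]

\begin{lem}\label{lem:nondeg}
The $h_\lambda$ have no common zero on $\Proj S$. The variety $Y$ is smooth of dimension $n$, with trivial canonical bundle.
\end{lem}
\begin{proof}
By properness, it is enough to treat a point of the closed fiber. There, the $b$ with $e_b\neq0$ form a non-empty simplex. Choose $\lambda$ that pairs to $1$ with one vertex $b$ and to $0$ with the others. Then $h_\lambda=c_be_b\neq0$ at the point.

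If the $df_i$ were dependent at a point of $Y$, then $f$ would have a critical point on $\widehat P$ off the zero section. The $h_\lambda$ are derivatives of $f$ along toric vector fields, so they would vanish there. By the first claim, all the $y^b$ would vanish there too. This contradicts \eqref{eq:dualbasis}. The canonical bundle is trivial by adjunction.
\end{proof}

Let $V=N/2N$. Call $\xi\in V$ \emph{even} or \emph{odd} according to $\pair\alpha\xi$. For $\sigma\in\cT$, put
\[
C_\sigma=\{w\in C: w\perp\sigma\},\qquad V_\sigma=\{\xi\in V:\pair a\xi=\eps(a)\text{ for all }a\in\sigma\}.
\]
By \eqref{eq:dualbasis}, $C_\sigma=\{0\}$ only if $\sigma$ contains all the $\alpha_i$. In that case every element of $V_\sigma$ is even. Otherwise $C_\sigma$ is spanned by a non-empty face of the convex hull of $\cB$, and we denote the induced triangulation of this face by $\cU_\sigma$.

Let $S_\sigma$ be the quotient of $S$ by the $e_w$ with $w\notin C_\sigma$. Define
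\[
\Pi_\sigma=S_\sigma\otimes_k k[V_\sigma],
\]
with basis $e_w[\xi]$. Translation by $C_\sigma$ preserves $V_\sigma$. So there is an involution
\[
\iota(e_w[\xi])=e_w[\xi+w].
\]
For an operator $x$ we write $x'=\iota x\iota$. Thus $e_v'$ sends $e_w[\xi]$ to $e_ve_w[\xi+v]$. For $x\in S$, the operator $x'$ commutes with $S$, and $x'^2=x^2$. Hence
\[
g=f+f'\qquad\text{satisfies}\qquad g^2=0.
\]
If $\sigma\subset\sigma_1$, there is a restriction map $\Pi_\sigma\to\Pi_{\sigma_1}$. It keeps $e_w[\xi]$ if $w\in C_{\sigma_1}$ and $\xi\in V_{\sigma_1}$, and kills it otherwise. It commutes with $S$ and with $\iota$. Let $\partial$ be the sum of the restriction maps that add one vertex.

\begin{defi}
The complex $\cK$ is $\bigoplus_{\sigma\in\cT}\Pi_\sigma$ with differential $g+\partial$. The element $e_w[\xi]\in\Pi_\sigma$ has cohomological degree $|\sigma|+\deg w$.
\end{defi}

Each term of $\cK$ is a free $R$-module of finite rank, and $\iota$ acts on $\cK$.

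\section{Local structure of the involution}\label{sec:local}

For a module $\Pi$ with an involution $\iota$ in characteristic $2$, we write $\Tate(\Pi)=\ker(1+\iota)/\im(1+\iota)$. Since $(1+\iota)^2=0$, a short exact sequence of such modules gives a long exact sequence for $\Tate$. For a module over $R$ or $k$, the superscript $(2)$ denotes base change along the Frobenius map of that ring. This base change is flat.

\subsection{Two commuting derivations}

\begin{lem}\label{lem:alg}
Let $\Pi$ be an $\F_2$-vector space graded by degree and parity. Let $\iota$ be an involution that preserves degree, and preserves parity in even degrees. Let $f$ and $D$ be even operators of degrees $1$ and $-1$. Suppose that $f'$ and $D'$ are odd and commute with both $f$ and $D$, that $f$ is injective, and that
\[
f^2=f'^2,\qquad D^2=0,\qquad Df+fD=1.
\]
Put $g=f+f'$, $\bar\Pi=\Pi/(f\Pi+f'\Pi)$ and $\Pi^\circ=\ker D\cap\ker D'$.
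\begin{itemize}
\item[(i)] The complex $\Pi^+=(\Pi_0^\odd\to\Pi_1\to\Pi_2\to\cdots)$, with differential $g$, has cohomology only in degree $1$. The map $g$ induces an isomorphism $\bar\Pi_0^\ev\simeq H^1(\Pi^+)$.
\item[(ii)] We have $\Pi=\Pi^\circ\oplus f\Pi^\circ\oplus f'\Pi^\circ\oplus ff'\Pi^\circ$ and $\bar\Pi=\Pi^\circ/f^2\Pi^\circ$.
\item[(iii)] If $f^2$ is injective on $\Tate(\Pi)$, the projection $\Pi\to\bar\Pi$ induces an isomorphism $\Tate(\Pi)/(f^2,ff')\simeq\Tate(\bar\Pi)$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Since $Dg+gD=1$, the operator $g$ is exact on $\Pi$. It is injective on $\Pi_0^\odd$, because the odd part of $gx$ is then $fx$. Finally,
\[
H^1(\Pi^+)=g\Pi_0/g\Pi_0^\odd\simeq\Pi_0/(g\Pi_{-1}+\Pi_0^\odd)=\bar\Pi_0^\ev.
\]

(ii) The identity $x=Dfx+fDx$ shows that $\Pi=\ker D+f\ker D$. Applying $D$ shows that the sum is direct. Now repeat the argument on $\ker D$ with $D'$ and $f'$. The operator $f^2=f'^2$ commutes with $D$ and $D'$, so it preserves $\Pi^\circ$. The formula for $\bar\Pi$ follows.

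(iii) The involution preserves the outer summands in (ii) and exchanges the middle ones. So $\Tate(\Pi)=\Tate(\Pi^\circ)\oplus ff'\,\Tate(\Pi^\circ)$. As $(ff')^2=f^4$, the quotient by $(f^2,ff')$ is $\Tate(\Pi^\circ)/f^2$. Since $f^2$ is injective on $\Pi^\circ$ and on $\Tate(\Pi^\circ)$, the long exact sequence identifies this quotient with $\Tate(\Pi^\circ/f^2\Pi^\circ)$.
\end{proof}

\subsection{The sheaves $\cQ$, $\cZ$ and $\cN$}
Fix $\sigma$ with $C_\sigma\neq\{0\}$. Let $T$ be either $S_\sigma$, or the Stanley-Reisner ring $k[\Gamma]$ of a subcomplex $\Gamma\subset\cU_\sigma$. Put $\Pi_T=T\otimes_k k[V_\sigma]$, with $\iota$ defined as before. The element $f$ is not a zero divisor in $T$, because $T$ is reduced and $f$ is non-zero on each component. The only exception is $\Gamma=\{\emptyset\}$, for which all the sheaves below are zero.

Let $\lambda$ run through a basis of $M$. By Lemma~\ref{lem:nondeg}, the affine sets $\{h_\lambda\neq0\}$ cover $\Proj S$. We describe sheaves by their sections on these sets and their intersections, and we write $\Cech$ for the \v Cech complex of this cover.

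Fix $h=h_\lambda$ and invert $h^2=h'^2$ in $\Pi_T$. Define
\[
\theta(e_w[\xi])=\pair\lambda{w+\xi}\,e_w[\xi],\qquad D=h^{-1}\theta.
\]
Then $\theta^2=\theta$, and $\theta$ commutes with $\theta'$ and with every $x'$ for $x\in S$. Also $\theta f+f\theta=h$ and $\theta h+h\theta=h$. Hence $Df+fD=1$ and $D^2=h^{-2}(\theta^2+\theta)=0$. So Lemma~\ref{lem:alg} applies to the localization of $\Pi_T$ on each set of the cover and on each intersection.

The modules $\bar\Pi_0^\ev$ define a coherent sheaf $\cQ_T$ on $\Proj S$, on which $\iota$ acts. Put
\[
\cZ_T=\ker(1+\iota)\subset\cQ_T,\qquad \cN_T=\im(1+\iota)\subset\cZ_T.
\]
The ring $S$ is finite over $R[e_b^2:b\in\cB]$, and $\iota$ is linear over this subring. So $\cZ_T$ and $\cN_T$ are coherent on the corresponding projective scheme, and their cohomology is finitely generated. Each even $\xi\in V_\sigma$ gives a global section $[\xi]$ of $\cZ_T$.

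\begin{prop}\label{pr:cartier}
There is an isomorphism $\cZ_T/\cN_T\simeq\cQ_T\tw$ taking $[\xi]$ to $[\xi]\otimes1$. It is compatible with quotient maps in $T$ and with restriction maps in $\sigma$.
\end{prop}
\begin{proof}
The involution permutes the basis of $\Pi_T$, and the fixed elements are the $e_{2w}[\xi]$. So $e_w[\xi]\otimes1\mapsto e_{2w}[\xi]$ is an isomorphism $\Pi_T\tw\simeq\Tate(\Pi_T)$. It carries $f\otimes1$ to $f^2$ and $h\otimes1$ to $h^2$. In particular, $f^2$ is injective on $\Tate(\Pi_T)$. Next,
\[
ff'e_{2w}[\xi]=\sum_{b,b_1}c_bc_{b_1}\,e_be_{b_1}e_{2w}[\xi+b_1].
\]
For $b\neq b_1$, the terms indexed by $(b,b_1)$ and $(b_1,b)$ are exchanged by $\iota$. So only the terms with $b=b_1$ contribute to $\Tate(\Pi_T)$, and $ff'$ corresponds to $f'\otimes1$. Now localize, apply Lemma~\ref{lem:alg}(iii), and take the even part of degree zero. None of the maps depends on $D$, which gives the gluing and the compatibilities.
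\end{proof}

\begin{lem}\label{lem:vanish}
Let $T$ be $S_\sigma$, or $k[\Gamma]$ with $\Gamma$ contractible. For $j\geq0$, the sheaf $\O(j)$ on $\Proj T$ has sections $T_j$ and no higher cohomology.
\end{lem}
\begin{proof}
By Hochster's formula \cite[Theorem 5.3.8]{BH}, the local cohomology of $k[\Gamma]$ vanishes in positive degrees, and in degree zero it is the reduced cohomology of $\Gamma$. This proves the claim for $k[\Gamma]$. Since $S_\sigma/t=k[\cU_\sigma]$ and $\cU_\sigma$ triangulates a polytope, the claim for $S_\sigma$ follows by Nakayama's lemma.
\end{proof}

\begin{prop}\label{pr:ord}
For every $T$ as above, $H^*(\cN_T)=0$.
\end{prop}
\begin{proof}
\emph{A simplex.} Suppose $T=k[e_b:b\in\tau]$ for a non-empty simplex $\tau$. The vertices of $\tau$ are independent in $V$, so they generate a group acting freely on $V_\sigma$. Hence $(\Pi_T,g)$ is a direct sum of tensor products, over $b\in\tau$, of the complexes
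\begin{equation}\label{eq:periodic}
k[\Z/2]\to e_b\,k[\Z/2]\to e_b^2\,k[\Z/2]\to\cdots,
\end{equation}
whose differential is $c_be_b$ times the sum of the two group elements. So $(\Pi_T,g)$ is exact in positive degrees. By Lemmas~\ref{lem:alg}(i) and~\ref{lem:vanish}, $\cQ_T$ has no higher cohomology, and $H^0(\cQ_T)$ is spanned by the sections $[\xi]$. Therefore $H^0(\cZ_T)$ surjects onto both $H^0(\cQ_T)$ and $H^0(\cQ_T\tw)$. The sequences
\[
0\to\cZ_T\to\cQ_T\xrightarrow{1+\iota}\cN_T\to0,\qquad 0\to\cN_T\to\cZ_T\to\cQ_T\tw\to0
\]
now give $H^i(\cN_T)\simeq H^{i+1}(\cZ_T)\simeq H^{i+1}(\cN_T)$ for all $i\geq0$. These groups vanish for large $i$, so they all vanish.

\emph{Exact sequences.} Consider either of the sequences
\begin{gather*}
0\to k[\Gamma_1\cup\Gamma_2]\to k[\Gamma_1]\oplus k[\Gamma_2]\to k[\Gamma_1\cap\Gamma_2]\to0,\\
0\to S_\sigma\xrightarrow{\,t\,}S_\sigma\to k[\cU_\sigma]\to0.
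\end{gather*}
After localizing, $\Pi^\circ$ is the image of the natural projector $DfD'f'$, and $f^2$ is injective on it. By Lemma~\ref{lem:alg}(ii), the corresponding sequence of sheaves $\cQ$ is exact. By Proposition~\ref{pr:cartier}, its last map is surjective on $\cZ/\cN$. It is also surjective on $\cN$, and hence on $\cZ$. So the sequence of sheaves $\cZ$ is exact, and so is the sequence of sheaves $\cN\simeq\cQ/\cZ$.

\emph{Conclusion.} A complex $\Gamma$ that is not a simplex is the union of two smaller subcomplexes. So the first sequence proves the claim for all $k[\Gamma]$ by induction. The second then shows that $t$ is bijective on the finitely generated $R$-module $H^*(\cN_{S_\sigma})$. This module is therefore zero.
\end{proof}

\section{Global computation}\label{sec:global}

\subsection{The generic fiber}
The Frobenius morphism is a homeomorphism, so we may regard $\O_{Y\tw}$ as a subsheaf of $\O_Y$. Put
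\[
\cP^L=L^{-1}\otimes_{\O_{Y\tw}}L.
\]
Since $L^2=F^*L\tw$, we have $F_*\cP^L=F_*L\otimes F_*L\otimes(L\tw)^{-1}$. So the exchange of factors acts on $\cP^L$.

\begin{prop}\label{pr:generic}
We have $H^{q+r}(\cK\otimes_RK)\simeq H^q(Y,\cP^L)$. Under this isomorphism, $\iota$ is the exchange of factors.
\end{prop}
\begin{proof}
We work on $P_K$. For $j\in\Z^r$ and $p\in\{0,1\}^r$, put
\[
\cG_j^p=(L^{-1}\otimes H^{j-p})\otimes_{\O_{P\tw}}(L\otimes H^p),
\]
where $H^j=\bigotimes H_i^{j_i}$. The bundle $H_i^2$ comes from $P\tw$, so it can be moved from one factor to the other. Thus only $p$ mod $2$ matters. Let $f_i$ act on the first factor, and write $f_i'$ for its action on the second. Let $\cG$ be the sum of the $\cG_j^p$ such that $j\geq0$, and $p_i=1$ whenever $j_i=0$. It is a complex graded by $\sum j_i$, with differential $g=\sum g_i$, where $g_i=f_i+f_i'$.

We claim that $\cG$ has cohomology only in degree $r$, and that multiplication by $g_1\cdots g_r$ identifies this cohomology with $\cG_0^0/(f_i,f_i')=\cP^L$. The claim is local, so we trivialize the line bundles. Let $\Lambda=K[z,z']/(z^2+z'^2)$, and consider the complex
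\begin{equation}\label{eq:model}
\Lambda\xrightarrow{\left(\begin{smallmatrix}z'\\z\end{smallmatrix}\right)}\Lambda^2\xrightarrow{\left(\begin{smallmatrix}z&z'\\z'&z\end{smallmatrix}\right)}\Lambda^2\xrightarrow{\left(\begin{smallmatrix}z&z'\\z'&z\end{smallmatrix}\right)}\cdots.
\end{equation}
The square matrix is a matrix factorization of $z^2+z'^2$, so its kernel equals its image. Hence \eqref{eq:model} has cohomology only in degree $1$, where it is $\Lambda/(z,z')$ with generator $(z,z')$. Locally, $\cG$ is obtained from the tensor product of $r$ copies of \eqref{eq:model} by the base change
\[
\Lambda^{\otimes r}\to\O_P\otimes_{\O_{P\tw}}\O_P,\qquad z_i\mapsto f_i,\quad z_i'\mapsto f_i'.
\]
Near a point of $Y$, the $f_i$ are part of a system of \'etale coordinates, so this map is flat and the claim follows. Near any other point, some $f_i$ is a unit, and the $i$th factor becomes split exact. This proves the claim.

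Next we resolve $\cG$. Let $w,v\in N$ have last $r$ coordinates $j$ and $p$. The rational section $y^{w-v}\otimes y^v$ of $\cG_j^p$ depends only on $w$ and on the class $\xi\in V$ of $v$. Denote it by $y^w[\xi]$. In this notation $f'$ acts as in Section~\ref{ssec:K}, and the exchange of factors on $\cG_0^0$ is $\iota$.

Consider the chart of $P$ given by a maximal simplex $\rho\in\cT$. The two factors of $y^{w-v}\otimes y^v$ are regular there if and only if
\[
\eps(a)-1\;\leq\;\pair av\;\leq\;\eps(a)-1+\pair aw
\]
for all $a\in\rho$ other than the $\alpha_i$. The sheaf $\cG_j^p$ is locally free over $\O_{P\tw}$, and $\rho$ is a basis of $M$. So the sections of $\cG$ on this chart have as a basis those $y^w[\xi]$ for which every $a\in\rho$ satisfies
\begin{equation}\label{eq:regular}
\pair aw>0,\qquad\text{or}\qquad \pair aw=0\ \text{ and }\ \pair a\xi\neq\eps(a).
\end{equation}
For $a=\alpha_i$, this is the condition on $j_i$ and $p_i$ in the definition of $\cG$.

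Let $\O_\sigma$ be the direct image on $P$ of the structure sheaf of the orbit closure in $\widehat P$ indexed by $\sigma\in\cT$. The restriction maps give a sequence
\[
0\to\cG\to\O_\emptyset\otimes k[V]\xrightarrow{\partial}\bigoplus_{|\sigma|=1}\O_\sigma\otimes k[V_\sigma]\xrightarrow{\partial}\bigoplus_{|\sigma|=2}\O_\sigma\otimes k[V_\sigma]\to\cdots,
\]
compatible with $g$ and $\iota$. It is exact. Indeed, on the chart of $\rho$, a monomial $y^w[\xi]$ with $\pair aw\geq0$ for all $a\in\rho$ appears in the term $\sigma$ precisely when
\[
\sigma\subset\{a\in\rho:\pair aw=0,\ \pair a\xi=\eps(a)\}.
\]
It therefore contributes the augmented cochain complex of this simplex. That complex is acyclic unless the simplex is empty, which is condition \eqref{eq:regular}.

Each $\O_\sigma$ is a sum of globally generated line bundles on a complete toric variety, so it has no higher cohomology \cite{Da}. Its space of sections is $S_\sigma\otimes K$. Hence $\cK\otimes K$ computes the hypercohomology of $\cG$.
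\end{proof}

\subsection{The special fiber}
Let $W=\widehat P^\vee(\R)$, a real vector bundle of rank $r$ over $P^\vee(\R)$. Let $W^*$ be the complement of the zero section. For $\tau\in\cU$, let $V/\tau$ denote the quotient of $V$ by the span of $\tau$. The connected components of the real toric orbits are open cells
\[
O(\tau,\xi),\qquad \tau\in\cU,\ \xi\in V/\tau,
\]
of dimension $n+2r-|\tau|$. We call them orthants. The map $-\log|\cdot|$ identifies $O(\tau,\xi)$ with $N_\R/\R\tau$.

For a non-empty $\sigma\in\cT$ with $\sigma\perp\tau$, let $O(\sigma,\tau,\xi)\subset O(\tau,\xi)$ be the locus where $\min_{a\perp\tau}(\mu(a)+\pair a\cdot)$ is attained exactly on $\sigma$. It is an open cell of codimension $|\sigma|-1$ in the orthant. These cells decompose $W^*$, which is the product of $\R_{>0}$ with a compact regular cell complex. The facets of a cell are obtained by adding one vertex to $\sigma$ or to $\tau$, subject to $\sigma\perp\tau$. Let $U\subset W^*$ be the union of the cells with $\xi\in V_\sigma/\tau$. These are the cells on which all dominant monomials of $G$ are positive.

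We use Viro's patchworking theorem \cite{Vi}, \cite[Chapter 11]{GKZ}, in its tropical formulation; see \cite{RS}. We apply it to the hypersurface $\{G=0\}$ in the projectivization of $\widehat P^\vee$, and lift the result to $W^*$. It says the following.

\begin{thm}[Viro]\label{tm:viro}
For small $s>0$, the variety $X$ is smooth, and there is a homeomorphism of $W^*$ that preserves each orthant and carries $\{G>0\}$ onto $U$.
\end{thm}

\begin{prop}\label{pr:special}
We have $H^{q+r}(\cK\otimes_Rk)\simeq H^q(\Sigma;k)$.
\end{prop}
\begin{proof}
Rescaling the generators of $k[\cU]$, we may assume $c_b=1$. For $\tau\in\cU$, put $e_\tau=\prod_{b\in\tau}e_b$. Let $\cK_0\subset\cK\otimes k$ be spanned by the elements $e_\tau x\in\Pi_\sigma\otimes k$, where $\sigma\perp\tau$ and $x\in k[V_\sigma]$ is invariant under translation by $\tau$. It is a subcomplex.

Filter both complexes by $|\sigma|$ plus the size of the support of $w$. The graded piece of $\cK\otimes k$ indexed by $(\sigma,\tau)$ is $e_\tau k[e_b:b\in\tau]\otimes k[V_\sigma]$. It is a sum of tensor products of the complexes \eqref{eq:periodic}, each with its first term removed. So its cohomology is $e_\tau$ times the invariants of $\tau$. The filtration is finite, so $\cK_0\to\cK\otimes k$ is a quasi-isomorphism.

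Orbit sums give a basis of $\cK_0$ indexed by triples $(\sigma,\tau,\xi)$, with $\sigma\perp\tau$ and $\xi\in V_\sigma/\tau$. Such a triple has degree $|\sigma|+|\tau|$. Its differential is the sum of all triples obtained by adding one vertex to $\sigma$ or to $\tau$.

The triples with $\sigma\neq\emptyset$ span a subcomplex, which is the cellular Borel-Moore chain complex of $U$. The quotient is the Borel-Moore chain complex of $W$, decomposed into orthants. The component of the differential from the quotient to the subcomplex sends an orthant to the sum of its top-dimensional cells that lie in $U$. So it represents restriction from $W$ to the open subset $U$.

This restriction factors through $W^*$. The homeomorphism of Theorem~\ref{tm:viro} preserves the orthants, so it acts trivially on the Borel-Moore homology of $W^*$ with coefficients in $k$. Comparing with the long exact sequence of the closed set $\{G\leq0\}\subset W$, we obtain
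\[
H^i(\cK_0)\simeq H^{BM}_{n+2r-i}(\{G\leq0\};k).
\]
The function $G$ is linear on the fibers of $W\to P^\vee(\R)$, and it vanishes on a whole fiber precisely over $\Sigma$. Over the complement of $\Sigma$, the set $\{G\leq0\}$ is a bundle of closed half-spaces, and so has no Borel-Moore homology. Over $\Sigma$ it is a vector bundle of rank $r$. Hence $H^{q+r}(\cK_0)\simeq H_{n-q}(\Sigma;k)\simeq H^q(\Sigma;k)$.
\end{proof}

\subsection{Absence of torsion}

\begin{prop}\label{pr:free}
The $R$-modules $H^i(\cK)$ are free, and $\iota$ acts on them as the identity.
\end{prop}
\begin{proof}
Let $\cK^+\subset\cK$ be spanned by the $e_w[\xi]$ with $w\neq0$ or $\xi$ odd. The quotient $\cC$ has as a basis the even elements of the sets $V_\sigma$, and its differential is $\partial$. It is defined over $\F_2$, so $\cC\tw=\cC$. The complex $\cK$ is the cone of $g:\cC[-1]\to\cK^+$.

Write $\cQ_\sigma$ for $\cQ_{S_\sigma}$, and put $\cQ_\sigma=0$ if $C_\sigma=\{0\}$. Recall that such $\sigma$ contribute nothing to $\cK^+$. The $\cQ_\sigma$ form a finite complex $\cQ^\bullet$ under $\partial$, with subcomplexes $\cN^\bullet\subset\cZ^\bullet$. The sections $[\xi]$ define a chain map
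\[
\kappa:\cC\to\Cech(\cZ^\bullet)\subset\Cech(\cQ^\bullet).
\]
Let $\mathcal E_\sigma$ be the complex of sheaves on $\Proj S$ with local sections $\Pi_1/g\Pi_0^\odd\to\Pi_2\to\cdots$, where $\Pi$ is the localization of $\Pi_\sigma$. By Lemmas~\ref{lem:vanish} and~\ref{lem:alg}(i), there are $\iota$-equivariant quasi-isomorphisms
\[
\cK^+\longrightarrow\Cech(\mathcal E^\bullet)\xleftarrow{\ g\ }\Cech(\cQ^\bullet)[-1].
\]
The two resulting maps from $\cC[-1]$ to the middle term agree, since both send $[\xi]$ to $g[\xi]$. So $\cK[1]$ is equivariantly quasi-isomorphic to $\Cone(\cC\to\Cech(\cQ^\bullet))$.

By Proposition~\ref{pr:cartier}, there are chain maps
\[
\Cone\bigl(\cC\to\Cech(\cQ^\bullet)\bigr)\longleftarrow\Cone\bigl(\cC\to\Cech(\cZ^\bullet)\bigr)\longrightarrow\Cone\bigl(\cC\to\Cech(\cQ^\bullet)\bigr)\tw.
\]
The left map is injective with cokernel $\Cech(\cN^\bullet)$. The right map is surjective with kernel $\Cech(\cN^\bullet)$. By Proposition~\ref{pr:ord}, both are quasi-isomorphisms.

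The involution is the identity on the middle complex, so it is the identity on $H^i(\cK)$. Moreover, $H^i(\cK)\simeq H^i(\cK)\tw$. This module is finitely generated, and $(R/t^m)\tw=R/t^{2m}$. So the length of its torsion submodule equals twice itself, and is zero.
\end{proof}

\subsection{Proof of Theorem~\ref{tm:main}}
The canonical bundles of $Y$ and $Y\tw$ are trivial. By duality for the finite flat morphism $F$, there is a map $\mathrm{Tr}:F_*\O_Y\to\O_{Y\tw}$ such that $(x,x_1)\mapsto\mathrm{Tr}(xx_1)$ is a perfect pairing between $F_*L^{-1}$ and $F_*L$. Hence
\begin{equation}\label{eq:end}
\mathcal End(F_*L)\simeq F_*\cP^L,\qquad \Ext^q(F_*L,F_*L)\simeq H^q(Y,\cP^L).
\end{equation}
By Proposition~\ref{pr:free}, the spaces $H^{q+r}(\cK\otimes K)$ and $H^{q+r}(\cK\otimes k)$ have the same dimension. Propositions~\ref{pr:generic} and~\ref{pr:special} now give the first claim.

The dimension of $\Ext^q(F_*L,F_*L)$ is constant on a dense open subset of the affine space of coefficients over $\F_2$. Take $k=\F_2(c_b:b\in\cB)$, with the $c_b$ algebraically independent. Then $Y$ lies over the generic point of that space. This proves the second claim.\qed

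\subsection{Proof of Theorem~\ref{tm:dual}}
Since $F_*(L^2)=L\tw\otimes F_*\O_Y$, the formula $\mathrm{Tr}(xx_1)$ defines a symmetric form on $F_*L$ with values in $L\tw$. It is non-degenerate by the duality just used. Under \eqref{eq:end}, the adjoint is the exchange of factors. By Propositions~\ref{pr:generic} and~\ref{pr:free}, it is the identity on cohomology. The adjoint reverses products, so in characteristic two the algebra is commutative.\qed

\section{Examples}\label{sec:ex}

A dilated standard simplex has a regular unimodular triangulation. For the dilation by $n+2$ in dimension $n+1$, restrict such a triangulation to the boundary and take the cone from the interior lattice point. The result satisfies (i)--(iii). The polar simplex has an obvious triangulation of this kind. So both the hypersurface of degree $n+2$ in $\PP^{n+1}$ and its mirror occur as $X$ in class $\cM$.

\subsection{Plane cubics}
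Let $X$ be a cubic curve. The mirror $Y$ meets only the three toric divisors indexed by the vertices of the Newton triangle, and meets each once. So $\deg L$ is the number of monomials among $x_0^3,x_1^3,x_2^3$ whose coefficient has the same sign as that of $x_0x_1x_2$. The only differential in Theorem~\ref{tm:ss} is $d_1(1)=\deg L$. Thus $\Sigma$ has two components if $\deg L$ is even, and one otherwise.

\subsection{The K3}
Let $n=2$ and $r=1$. The only differentials that can be non-zero are the maps $H^0(\O)\to H^1(\Omega^1)\to H^2(\Omega^2)$. We have $\chi(\Sigma)=-16$. If $c_1(L)=0$ in $H^1(\Omega^1)$, the Betti numbers of $\Sigma$ are $(2,20,2)$. These agree with the union of a sphere and a surface of genus $10$ found in \cite{CMS}. Otherwise they are $(1,18,1)$.

\subsection{The quintic}
For $n=3$, the differential $d_1$ sends the class of a divisor $D$ to $D^2+DL$. This has the same form as the maps of \cite{AP1,Ma}. If $X$ is the mirror quintic, then $Y$ is a quintic in $\PP^4$. Corollary~\ref{cor:fano} gives $b_1(\Sigma)=101$ for every choice of signs. For the untwisted involution, this is the value found in \cite{AP1,AP2}.

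\subsection{Higher dimensions}
Let $n\geq2$, and let $X$ be the mirror of a hypersurface $Y\subset\PP^{n+1}$ of degree $n+2$. Write $\eta$ for the hyperplane class and $L=\O(\ell)$. Then $\delta(\eta^q)=(q+\ell)\eta^{q+1}$. By Corollary~\ref{cor:fano}, $\Sigma$ has two components if $\ell$ is even and one if $\ell$ is odd, and
\[
b_q(\Sigma)=h^{n-q,q}(Y),\qquad 0<q<n/2.
\]
For instance, each of these real mirrors of the septic fivefold has $b_1=1667$ and $b_2=18327$.

\section{Steenrod squares}\label{sec:sq}

We now prove Theorem~\ref{tm:ss} and Corollary~\ref{cor:fano}. The first differential below has the same shape as the one in Pardon's spectral sequence for Witt groups \cite{To}.

\begin{proof}[Proof of Theorem~\ref{tm:ss}]
Let $\cP=\O_Y\otimes_{\O_{Y\tw}}\O_Y$, and let $I$ be the kernel of the multiplication $\cP\to\O_Y$. In \'etale coordinates $z_i$, we have
\[
\cP=\O_Y[\zeta_1,\dots,\zeta_n]/(\zeta_1^2,\dots,\zeta_n^2),\qquad \zeta_i=z_i\otimes1+1\otimes z_i.
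\]
Every section of $I$ has square zero. So $I^p/I^{p+1}=\Omega_Y^p$, compatibly with products.

If $L$ has transition functions $\gamma_{ij}$, then $\cP^L$ is an invertible $\cP$-module with transition functions $\gamma_{ij}^{-1}\otimes\gamma_{ij}=1+x_{ij}$. Here $x_{ij}\in I$ reduces to $d\log\gamma_{ij}$. So the filtration $I^p\cP^L$ also has graded pieces $\Omega_Y^p$. By Theorem~\ref{tm:main} and \eqref{eq:end}, its spectral sequence has the stated abutment.

Write $d^L$ for the first differential, and define $\Sq^2=d^\O$. The spectral sequence of $\cP$ is multiplicative, and that of $\cP^L$ is a module over it. So $\Sq^2$ is a derivation, and $d^L(x)=\Sq^2x+x\,d^L(1)$. The local generators of $\cP^L$ differ by the factors $1+x_{ij}$, so $d^L(1)=c_1(L)$. Finally, the cocycle condition for $1+x_{ij}$ reads
\[
x_{ij}+x_{jl}+x_{il}=x_{ij}x_{jl}.
\]
This says that $\Sq^2c_1(L)=c_1(L)^2$, and it applies to any line bundle.
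\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fano}]
The same spectral sequence is defined for $P$, and it maps to that of $Y$. Since $P$ is smooth, projective and toric, $H^q(P,\Omega^p)$ vanishes for $p\neq q$, and the ring $\bigoplus_qH^q(P,\Omega^q)$ is $\Ch^*\otimes K$ \cite{Da}. This ring is generated by divisors. So on $P$ we have $d_1=\delta$, and $d_j=0$ for $j\geq2$.

Bott vanishing holds on $P$ in every characteristic \cite{BTLM}, and $Y$ is ample. The usual induction with the restriction and conormal sequences shows that $H^q(P,\Omega^p)\to H^q(Y,\Omega^p)$ is bijective for $p+q<n$ and injective for $p+q=n$. By Serre duality, $E_1^{p,q}$ for $Y$ vanishes unless $p=q$ or $p+q=n$. By Riemann-Roch, the Hodge numbers of $Y$ are therefore the same as in characteristic zero.

Fix $q$ with $2q<n$. The terms that contribute to $b_q(\Sigma)$ are $E^{q,q}$ and $E^{n-q,q}$. The differentials out of $E^{n-q,q}$ have zero target. A differential into it can only come from $E^{q-1,q-1}$, on page $n-2q+1\geq2$. A $d_1$-cycle in $E_1^{q-1,q-1}$ comes from a $d_1$-cycle on $P$, because restriction is injective in bidegree $(q,q)$. It is therefore a permanent cycle. So $E^{n-q,q}$ contributes $h^{n-q,q}(Y)$.

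The only differential into $E^{q,q}$ is $\delta$. A higher differential out of it can only land in $E^{n-q-1,q+1}$, with $2(q+1)<n$, and we have just shown that this differential vanishes. It remains to find the kernel of $d_1$ on $\Ch^q\otimes K$. If $2q<n-1$, restriction is injective in bidegree $(q+1,q+1)$, so the kernel is that of $\delta$. If $2q=n-1$, Serre duality shows that $d_1x=0$ if and only if
\[
\int_Y\delta x\cdot x_1=\int_Pc_1(P)\,\delta x\cdot x_1=0\qquad\text{for all }x_1\in\Ch^q.
\]
By Poincar\'e duality on $P$, this is equivalent to $c_1(P)\,\delta x=0$. This proves the formula for $b_q(\Sigma)$. The formula for $\chi(\Sigma)$ is immediate from Theorem~\ref{tm:ss}.
\end{proof}

\end{document}
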